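\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\EE{\mathbb E}\def\PP{\mathbb P}
\def\cC{\mathcal C}\def\cV{\mathcal V}\def\cY{\mathcal Y}\def\cL{\mathcal L}
\def\hh{\mathfrak h}\def\hs{\mathsf h}\def\one{\mathbf 1}
\def\eps{\varepsilon}\def\les{\lesssim}\def\ges{\gtrsim}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The longest edge of the shortest matching of random points in the square}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the size of the longest edge in the matching of minimal total length between two samples of $n$ uniform points in the unit square. With high probability it is $n^{-1/2}\exp(\Theta(\sqrt{\log n\log\log n}))$. In units of the distance between neighboring points, it is therefore smaller than every power of $n$ and larger than every power of $\log n$. The main ingredient is a comparison principle. Near a segment on which its slope is almost one, the Kantorovich potential approximately solves an explicit elliptic equation, with errors that we control jointly over all scales. The upper bound follows by iterating from small to large scales, and the lower bound by iterating in the opposite direction under a change of measure.
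\end{abstract}

\tableofcontents

\section{Introduction}

Let $X_1,\dots,X_n$ (the red points) and $Y_1,\dots,Y_n$ (the blue points) be independent and uniform in $[0,1]^2$. We consider a permutation $\pi$ solving
\begin{equation}\label{eq:problem}
\min_\pi\sum_{i=1}^n|X_i-Y_{\pi(i)}|
\end{equation}
and ask for the length of its longest edge, $\ell_n:=\max_i|X_i-Y_{\pi(i)}|$.

The value of \eqref{eq:problem} is well understood. Ajtai, Koml\'os and Tusn\'ady \cite{AKT} proved that it is of order $\sqrt{n\log n}$, and we refer to \cite{Tal} for the theory which grew out of this result. Exact asymptotics were found for the quadratic cost in \cite{AST}, and very recently for other exponents, including the linear one, see \cite{AGGT,HWWM}. Much less is known about individual edges. Leighton and Shor \cite{LS} showed that the smallest possible longest edge of a matching has order $n^{-1/2}(\log n)^{3/4}$ (see \cite{COPW} for a recent refinement). This bounds $\ell_n$ from below. For the quadratic cost, the displacement has been described in \cite{AGT,GHO}. In that case a long edge forces the edges around it to be long too, so that bounds on averages give bounds on the maximum. This mechanism rests on strict convexity and is absent for \eqref{eq:problem}. For the dependence of edge lengths on the exponent, mostly on the line, see \cite{HJW}. To our knowledge, the Leighton--Shor bound was the best lower bound on $\ell_n$, and no upper bound of the form $n^{-c}$ was available.

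We prove that the truth lies strictly between the logarithmic and the polynomial scales.

\begin{theorem}\label{theo:main}
There are constants $0<c<C<\infty$ such that for $n$ large enough, with probability at least $1-n^{-10}$,
\[
\exp\Big(c\sqrt{\log n\,\log\log n}\Big)\le\sqrt n\,\ell_n\le\exp\Big(C\sqrt{\log n\,\log\log n}\Big).
\]
\end{theorem}

In particular $\ell_n=n^{-1/2+o(1)}$. On the other hand, one cannot solve \eqref{eq:problem} by allowing each point only a polylogarithmic number of nearest neighbors. We do not prove that $\log(\sqrt n\,\ell_n)/\sqrt{\log n\log\log n}$ converges.

\subsection{Main ideas for the proof of Theorem \ref{theo:main}}

Rescale the square to have area $n$. By Kantorovich duality there is a $1$-Lipschitz function $u$ whose slope equals one along every edge of the matching. We study segments of length $r$ along which the slope is $1-\eta$ with $\eta\ll1$. The natural neighborhood of such a segment is a rectangle of size $r\times r\sqrt\eta$, and we write $\tau$ for the logarithm of its area.

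We combine a deterministic estimate for one scale with a stochastic control of the errors at all scales. This architecture is that of large-scale regularity theory \cite{AS}, which was brought to the quadratic matching problem in \cite{GHO}. A scale-by-scale analysis of a related problem with logarithmically growing effective energy can be found in \cite{OPW}.

\subsubsection{The stochastic part}

A potential of average slope $1-\eta$ has little room to oscillate, and it gains about $\eta^{3/4}\sqrt\tau$ per unit area from the small-scale fluctuations of the points. We define this effective Hamiltonian by superadditivity, as in \cite{DM}. Two observations identify it, together with its derivative, up to a relative error $\tau^{-1/2}$. First, the invariance of the Poisson process under area-preserving linear maps implies that its power $4/3$ is concave. Second, the unit disc may be replaced by its osculating parabola at bounded cost (Lemma \ref{lem:kappa}). We then show that coarse-graining produces a relative error of only $\log\tau/\tau$ in the energy (Proposition \ref{prop:main}). As a consequence, the rescaled potential obeys the comparison principle for an explicit elliptic operator up to an error $t$, except with probability about $\exp(-c\tau t^2)$. These probabilities multiply across scales (Lemma \ref{lem:Theta} and Proposition \ref{prop:comparison}).

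\subsubsection{The deterministic part}

Lemma \ref{lem:twopoint} is a version with errors of the doubling of variables of Ishii and Lions \cite{IL}. It implies that a segment of slope $1-\eta$ can be exchanged for one twice as long, at the price of multiplying $\eta$ by $1+Ct$. Starting from an edge of length $\ell$ and $\eta=1/\ell$, this cannot go on beyond the size of the square. Hence $\log\ell$ is essentially bounded by the sum of the errors $t_\tau$. A union bound over the location of the edge gives $\sum\tau t_\tau^2\les\log n$, so that
\[
\sum_{\tau\le\log n}t_\tau\les\Big(\log n\sum_{\tau\le\log n}\frac1\tau\Big)^{1/2}\sim\sqrt{\log n\log\log n}.
\]
For the lower bound we realize the case of equality. By displacing a few points at each scale we force $\eta$ to decrease, at a total cost in probability which is a small power of $n$. A concentration argument then shows that this happens somewhere in the square.

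\subsection{Outline}

Section \ref{sec:prelim} contains the notation, the elliptic estimate and the probabilistic tools. In Section \ref{sec:main} we study the effective Hamiltonian, prove the coarse-graining estimate and deduce the comparison principle. The two bounds of Theorem \ref{theo:main} are proved in Sections \ref{sec:upper} and \ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The letters $c,C$ stand for positive universal constants which may change from line to line, while numbered constants are fixed. We write $a\les b$ for $a\le Cb$, and $a\sim b$ if also $b\les a$. A hypothesis $a\ll b$ means $a\le cb$ for a sufficiently small $c$. The parameters $n$, $A$ and $m$ are large. We denote by $B_r$ the centered disc of radius $r$ and put $Q:=[-1,1]^2$. The convolution of $\zeta$ with a standard mollifier $\phi_\rho$ supported in $B_\rho$ is written $\zeta_\rho$. Conditions on derivatives of Lipschitz functions are understood almost everywhere.

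For $0\le\eta\le1$ let
\[
K_\eta:=\{q\in\R^2:\ q_2^2+\eta(1-q_1)^2\le2(1-q_1)\}.
\]
These convex sets satisfy $B_1\subset K_\eta\subset K_0$. For $\eta>0$ they are affine images of the unit disc:
\begin{equation}\label{eq:disc}
(1-\eta)e_1+\diag(\eta,\sqrt\eta)K_\eta=\overline B_1.
\end{equation}
Although the parabola $K_0$ is unbounded, $\nabla v\in2K_0$ implies the one-sided estimate
\begin{equation}\label{eq:onesided}
v(x+h)\le v(x)+3h_1\qquad\text{for }|h_2|\le h_1.
\end{equation}
Let $\cC$ be the set of Lipschitz functions $\zeta$ which vanish outside $100Q$ and satisfy $\nabla\zeta\in2K_0$. For $\zeta\in\cC$, a convex set $P$ and a grid of squares $I$ of side $s\le1$, we have
\begin{equation}\label{eq:BV}
\sup|\zeta|+\int|\nabla\zeta|\les1,\qquad\sum_Is^2\osc_I(\one_P\zeta)\les s.
\end{equation}
The first bound follows from $\int\partial_1\zeta=0$ and $\frac14(\partial_2\zeta)^2\le2-\partial_1\zeta$. For the second, if $x_I$ is the center of $I$, then \eqref{eq:onesided} gives $\osc_I\zeta\le\zeta(x_I-2se_1)-\zeta(x_I+2se_1)+Cs$. This telescopes along rows, and only $C/s$ squares meet $\partial P\cap100Q$.

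\subsection{An elliptic estimate}

Define
\[
H_0(q):=\big(1-q_1-\tfrac12q_2^2\big)^{3/4},\qquad\cL\varphi:=-\nabla\cdot DH_0(\nabla\varphi)=-D^2H_0(\nabla\varphi):\nabla^2\varphi.
\]
The matrix $-D^2H_0$ is smooth and positive definite on $\overline B_{1/2}$. Let $B$ be a disc, $\eps>0$ and $f\in\R$. We call $v\in C(\overline B)$ an \emph{$(\eps,f)$-solution} in $B$ if the following holds for both signs, every open $U\subset B$, and every $\varphi\in C^{1,1}(\R^2)$ with $|\nabla\varphi|\le\frac14$ and $|\nabla^2\varphi|\le1/\eps$:
\begin{equation}\label{eq:defsol}
\pm(\cL\varphi+f)\le0\text{ in }U\quad\Longrightarrow\quad\sup_U\pm(v-\varphi)\le\sup_{\partial U}\pm(v-\varphi)+\eps.
\end{equation}

\begin{lemma}\label{lem:twopoint}
For every $\Lambda\ge1$ there is $\rho_*\in(0,\frac18]$ with the following property. Let $\rho\le\rho_*$, let $\eps$ be small enough in terms of $\rho$ and $\Lambda$, and let $|f_\pm|\le1$ and $|q|\le\frac18$. Let $v_\pm$ be $(\eps,f_\pm)$-solutions in $B_\rho$ with $v_\pm(0)=0$ and
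\begin{equation}\label{eq:twopoint}
v_+(x)-v_-(y)\le q\cdot(x-y)+\Lambda|x-y|^2+\eps\qquad\text{for }x,y\in B_\rho.
\end{equation}
Then, with constants depending on $\rho$ and $\Lambda$,
\begin{itemize}
\item[(i)] $f_--f_+\le C\eps$;
\item[(ii)] if $f_+=f_-$, then $v_--v_+\le C\eps$ in $B_{\rho/16}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $f_+\le f_-$.

\emph{Step 1.} [A smooth solution between $v_+$ and $v_-$] By \eqref{eq:twopoint}, for $z\in\R^2$,
\[
\sup_{x\in B_\rho}\big(v_+(x)-\eps+q\cdot(z-x)-2\Lambda|z-x|^2\big)\le\inf_{y\in B_\rho}\big(v_-(y)+q\cdot(z-y)+2\Lambda|z-y|^2\big).
\]
The left side is semiconvex and the right side is semiconcave, with constant $4\Lambda$. Ilmanen's lemma \cite{Ber} states that between two such functions lies some $V\in C^{1,1}$ with $|\nabla^2V|\les\Lambda$. Thus $v_+-\eps\le V\le v_-$ in $B_\rho$, and $|V(z)-q\cdot z|\le2\Lambda|z|^2+\eps$. For $\eps\le\rho^2$ it follows that $|\nabla V-q|\les\Lambda\rho$ in $B_{2\rho}$. After cutting off $V-q\cdot z$ outside $B_\rho$, this holds in $\R^2$.

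We solve $\cL w+f_-=0$ in $B_\rho$ with $w=V$ on $\partial B_\rho$. Rescaled to the unit disc, the equation for $w-V$ is a perturbation of size $\Lambda\rho$ of the equation with constant coefficients $-D^2H_0(q)$. If $\Lambda\rho\ll1$, the contraction principle in $W^{2,4}\cap W_0^{1,4}$ and interior Schauder estimates \cite{GT} give a solution with
\[
|\nabla(w-V)|\les\Lambda\rho,\qquad|\nabla^2w|\les1/\dist(\cdot,\partial B_\rho).
\]
Cutting off $w-V$ at distance $C\eps$ from $\partial B_\rho$ turns $w$ into a test function for \eqref{eq:defsol}. From now on constants may depend on $\rho$ and $\Lambda$. We obtain
\begin{equation}\label{eq:between}
v_+-C\eps\le w\le v_-+C\eps\quad\text{in }B_{\rho/2},\qquad\text{hence}\quad|w(0)|\les\eps.
\end{equation}
If $b$ is small in $C^2$, then $w+b$ is again a test function in $B_{\rho/2}$, and there
\begin{equation}\label{eq:linearize}
\cL(w+b)+f_-=-D^2H_0(\nabla w+\nabla b):\nabla^2b+O(|\nabla b|).
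\end{equation}

\emph{Step 2.} [Proof of (i)] Take $b:=c(f_--f_+)(|x|^2-\rho^2/4)$. By \eqref{eq:linearize}, $\cL(w+b)+f_+\le0$ in $B_{\rho/2}$. Hence $0=v_+(0)\le w(0)+b(0)+C\eps$, which is (i).

\emph{Step 3.} [Proof of (ii)] We use Serrin's proof of the planar Harnack inequality \cite{Ser}. Rescale $B_{\rho/2}$ to $B_1$ and let $g:=w+C\eps-v_+\ge0$, so that $g(0)\les\eps$. We show that $g\les\eps$ in $B_{1/8}$. The same argument applies to $v_--w+C\eps$, and (ii) follows.

Let $M$ be a large constant. Suppose that $p$ is smooth, has no critical point in $\overline U$, and that $g\ge M\eps$ on $\partial U\cap\{p>0\}$. For $\alpha$ large, \eqref{eq:linearize} shows that $w-c_pM\eps(e^{\alpha p}-1)$ is a supersolution in $U$. Therefore
\begin{equation}\label{eq:barrier}
g\ge c_pM\eps\,p-\eps\qquad\text{in }U,
\end{equation}
where $c_p>0$ does not depend on $M$.

Assume that $g\ge(M+2)\eps$ at a point of $B_{1/8}$. By \eqref{eq:defsol} with $\varphi=w$, the component of $\{g>M\eps\}$ containing this point reaches $\partial B_1$. So $g\ge M\eps$ along a path $\gamma$ from $B_{1/8}$ to the circle. We choose coordinates in which $\gamma$ meets the circle only at $(0,1)$. The path separates the left arc from the right arc of the band $B_1\cap\{|x_2-\frac14|<\frac18\}$. Each component $U$ of the band minus $\gamma$ thus stays away from one of these arcs, and \eqref{eq:barrier} applies in $U$ with one of the functions $p=\frac12\pm x_1-128(x_2-\frac14)^2$. It follows that $g\ge cM\eps$ in a fixed disc around $(0,\frac14)$. A second application, in an annulus and with $p=\frac14-|x-(0,\frac14)|^2$, gives $g(0)\ge cM\eps$. This is impossible for $M$ large.
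\end{proof}

\subsection{The Poisson process and concentration}

A \emph{signed Poisson process of intensity $A$} is $\xi=A^{-1/2}(\mu^+-\mu^-)$, where $\mu^+$ (red) and $\mu^-$ (blue) are independent Poisson processes of intensity $A$. We write $\la\zeta,\xi\ra:=\int\zeta\,d\xi$ and, for a set $\cY$ of functions,
\[
W(\cY):=\EE\sup_{\zeta\in\cY}\la\zeta,\xi\ra.
\]
The functional $W$ is monotone, positively homogeneous, additive under Minkowski sums, and invariant under area-preserving affine changes of variables. Since $\xi$ is centered and independent on disjoint sets, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
W(\one_P\cY)\le W(\cY)\qquad\text{for every Borel set }P.
\end{equation}

We use two concentration inequalities. If adding a point at $x$ changes an integrable functional $Z(\xi)$ by at most $F(x)$, then by \cite[Proposition 3.1]{Wu}
\begin{equation}\label{eq:Wu}
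\PP[|Z-\EE Z|\ge t]\le2\exp\Big(-c\min\Big\{\frac{t^2}{A\int F^2},\frac t{\sup F}\Big\}\Big).
\end{equation}
If $Z$ is a function of independent variables and $Z_i$ is its infimum over the $i$-th variable, then by \cite[Theorem 6.7]{BLM}
\begin{equation}\label{eq:BLM}
\sum_i(Z-Z_i)^2\le\sigma^2\ \text{a.s.}\quad\Longrightarrow\quad\PP[Z-\EE Z\ge t]\le e^{-t^2/2\sigma^2}.
\end{equation}

Finally, a sparse set of points may be replaced by its mean when tested against $\cC$.

\begin{lemma}\label{lem:sparse}
Let $\nu$ be a sum of independent random Dirac masses, each of which may be absent. Assume that $\EE\nu$ has a density bounded by $A^{0.61}$, and let $P$ be convex. Then
\[
\sup_{\zeta\in\cC}\Big|\int_P\zeta\,d(\nu-\EE\nu)\Big|\les A^{0.46},
\]
both in expectation and with probability at least $1-\exp(-A^{1/200})$.
\end{lemma}

\begin{proof}
Cover $100Q$ by $CA^{0.3}$ squares $I$ of side $A^{-0.15}$, so that $\EE\nu(I)\le A^{0.31}$. The integral is at most $C\sum_I|\nu(I)-\EE\nu(I)|+2A^{0.31}\sum_I\osc_I(\one_P\zeta)$. The second term is bounded by \eqref{eq:BV}. By Bernstein's inequality, each summand of the first is at most $A^{0.16}$, in expectation and with probability $1-2\exp(-cA^{0.01})$.
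\end{proof}

\section{The main comparison result}\label{sec:main}

\subsection{The effective Hamiltonian}

Let $K$ be a closed convex neighborhood of $0$ and $U$ a parallelogram. We denote by $\cV(U,K,m)$ the set of Lipschitz functions $v$ which vanish outside $U$ and satisfy $\nabla v\in K$ and $|v|\le m$. At intensity one we define
\[
\hh(K,m):=\sup_U\frac{W(\cV(U,K,m))}{|U|},\qquad\kappa_\eta(m):=\hh(K_\eta,m).
\]
By homogeneity and invariance of $W$, for every invertible matrix $T$,
\begin{equation}\label{eq:affine}
\hh(TK,|\det T|^{1/2}m)=|\det T|^{1/2}\hh(K,m).
\end{equation}

\begin{lemma}\label{lem:h}
The function $\hh$ is monotone and concave in $(K,m)$, and $\kappa_\eta(m)\ges\sqrt{\log m}$. If $K\supset B_{1/2}$ and $R\gg m$, then
\begin{equation}\label{eq:local}
\hh(K,m)\le\big(1+C\sqrt{m/R}\big)R^{-2}\,W(\cV([0,R]^2,K,m)).
\end{equation}
\end{lemma}

\begin{proof}
Since $W(\cV(U,K,m))$ is superadditive in $U$, we may replace $U$ by arbitrarily large multiples of itself. Take a partition of unity subordinate to squares $I$ of side $R$ which overlap in strips of width $\sqrt{mR}$. It writes every $v\in\cV(U,K,m)$ as a sum of elements of $(1+C\sqrt{m/R})\cV(I,K,m)$, and \eqref{eq:local} follows. For general $K$ the same argument shows that $\hh$ is the limit along large squares. Concavity then follows from the additivity of $W$.

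A $1$-Lipschitz function on a square of side $m/2$ which vanishes at the center extends to an element of $\cV(U,\overline B_1,m)$, with $U$ a square of side $3m$. With probability at least $\frac12$, the small square contains at least $N:=\lfloor m^2/8\rfloor$ points of each color. On this event keep $N$ of each, chosen at random. The discarded points form a centered measure. By Jensen's inequality, duality and the lower bound of \cite{AKT} on the mean of \eqref{eq:problem}, we get $W(\cV(U,\overline B_1,m))\ges m\sqrt{N\log N}$. Since $K_\eta\supset\overline B_1$, this is the claim on $\kappa_\eta$.
\end{proof}

\begin{lemma}\label{lem:kappa}
Let $b:=\log m$.
\begin{itemize}
\item[(i)] The function $k(\eta):=\eta\,\kappa_\eta(m)^{4/3}$ is concave on $(0,1]$.
\item[(ii)] We have $\kappa_0(m)\les b^4$, and $0\le\kappa_0(m)-\kappa_\eta(m)\les1$ for $\eta\le b^{-20}$.
\end{itemize}
\end{lemma}

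\begin{proof}
\emph{Step 1.} [Proof of (i)] By \eqref{eq:disc}, for $\beta>0$ the set $\diag(\eta,\sqrt{\beta\eta})K_\eta$ has the support function
\[
j\mapsto\sqrt{j_1^2+\beta j_2^2}-(1-\eta)j_1.
\]
This is concave in $(\beta,\eta)$, and so is the square root $\beta^{1/4}\eta^{3/4}$ of the determinant. By \eqref{eq:affine} and Lemma \ref{lem:h}, the function $\beta^{1/4}k(\eta)^{3/4}$ is therefore concave. Apply this to two points $(k(\eta_i),\eta_i)$ and a convex combination $(\bar k,\bar\eta)$ of them. We get $\bar k^{1/4}k(\bar\eta)^{3/4}\ge\bar k$, that is, $k(\bar\eta)\ge\bar k$.

\emph{Step 2.} [The unit scale] Let $R:=\lceil m^2\rceil$ and $\cV:=\cV([0,2R]^2,K_0,m)$. As in \eqref{eq:BV},
\begin{equation}\label{eq:apriori}
\int|\partial_1v|+(\partial_2v)^2\les R^2\qquad\text{for }v\in\cV.
\end{equation}
Let $\bar v$ be obtained by averaging $v$ over unit squares $I$. We claim that
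\begin{equation}\label{eq:micro}
\EE\sup_{v\in\cV}|\la v-\bar v,\xi\ra|\les R^2.
\end{equation}
By \eqref{eq:onesided}, $\osc_Iv\le\omega_I+C$ with $\omega_I:=(\bar v(I-3e_1)-\bar v(I+3e_1))_+$. By \eqref{eq:apriori}, $\sum\omega_I+\sum(\omega_{I+e_2}-\omega_I)^2\les R^2$. Let $N_I$ be the number of points in $I$, which has mean $2$, and put
\[
J_I:=\sup_{l\ge0}\sum_{i=1}^l(N_{I-ie_2}-3).
\]
Then $\EE J_I^2\les1$ and $N_I\le3+J_{I+e_2}-J_I$. Summation by parts gives $\sum N_I\omega_I\les R^2+R(\sum J_I^2)^{1/2}$, where the last sum has $CR^2$ terms. This proves \eqref{eq:micro}.

\emph{Step 3.} [The larger scales] We claim that for all Lipschitz $w$ supported in $[0,2R]^2$,
\begin{equation}\label{eq:macro}
|\la\bar w,\xi\ra|\le Z_1\int|\partial_1w|+Z_2\int|\partial_2w|,\qquad\EE Z_1\les1,\quad\EE Z_2\les b^4,
\end{equation}
with $Z_1,Z_2$ not depending on $w$. Let $N:=\lceil b^3\rceil$ and let $w_j$ be obtained by averaging over cells of size $2^j\times2^jN$. We stop at the first level $j_*\les b$ at which one cell contains $[0,2R]^2$, and put $w_{j_*+1}:=0$. By Poincar\'e's inequality,
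\[
\int|\bar w-w_0|\les N\int|\partial_2w|,\qquad\int|w_j-w_{j+1}|\les2^j\int\big(|\partial_1w|+N|\partial_2w|\big).
\]
By \eqref{eq:Wu}, the expected maximum of $|\xi(I)|/|I|$ is $\les b$ over the unit squares involved, and $\les(b/|I|)^{1/2}\le2^{-j}/b$ over the cells of level $j$. Summing over $j$ gives \eqref{eq:macro}. Together with \eqref{eq:local}, \eqref{eq:apriori} and \eqref{eq:micro}, this yields $\kappa_0(m)\les b^4$.

\emph{Step 4.} [Truncation] Let $M:=b^8$. For $v\in\cV([0,R]^2,K_0,m)$ put
\[
v'(x):=\sup_{s\ge0}\big(v(x-se_1)-Ms\big).
\]
Then $v'\in\cV$ and $\partial_1v'\ge-M$, with equality on $\{v'>v\}$. By \eqref{eq:apriori} this set has area $\les R^2/M$, and hence $\int|\partial_2(v'-v)|\les R^2b^{-4}$. Now \eqref{eq:micro} and \eqref{eq:macro} give $\EE\sup_v|\la v'-v,\xi\ra|\les R^2$. Moreover,
\[
\nabla v'\in K_0\cap\{q_1\ge-M\}\subset\big(1+\eta(1+M)^2\big)K_\eta\subset(1+4b^{-4})K_\eta.
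\]
By \eqref{eq:local} we conclude that $\kappa_0(m)\le(1+Cb^{-4})\kappa_\eta(m)+C\le\kappa_\eta(m)+C$.
\end{proof}

From now on we work at intensity $A$, with the parameters
\begin{equation}\label{eq:parameters}
\tau:=\log A,\qquad0\le\eta\le\tau^{-20},\qquad\rho_0:=\tau^{-40},\qquad m:=\rho_0^2\sqrt A,\qquad\kappa:=\kappa_0(m).
\end{equation}
Thus $\sqrt\tau\les\kappa\les\tau^4$. For $q$ in the interior of $K_\eta$ let
\[
d(q):=\eta^{-1}\big(1-|(1-\eta+\eta q_1,\sqrt\eta\,q_2)|\big),
\]
with $d(q):=1-q_1-\frac12q_2^2$ if $\eta=0$. This function is concave, $d(0)=1$, and $d(q)\le1+|q|$. The effective Hamiltonian is
\begin{equation}\label{eq:defH}
H(q):=\hh\big(K_\eta-q,\,m\,d(q)^{3/4}\big)=d(q)^{3/4}\kappa_{\eta d(q)}(m).
\end{equation}
The equality holds by \eqref{eq:affine}, because \eqref{eq:disc} shows that $K_\eta-q$ is a linear image of $K_{\eta d(q)}$ with determinant $d(q)^{3/2}$. For $\eta=0$ a shear replaces the rotation. By Lemma \ref{lem:h}, $H$ is concave. Rescaling to intensity $A$, we have for every square $U$
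\begin{equation}\label{eq:WH}
W\big(\cV(U,K_\eta-q,\rho_0^2d(q)^{3/4})\big)\le|U|H(q).
\end{equation}

\begin{lemma}\label{lem:H}
Let $\Phi(q):=\sqrt{1+|q|^2}-1$. The function $H$ is $C\kappa$-Lipschitz on $B_{1/2}$. There is $c_1>0$ such that, for $|q|\le\frac14$ and $q+q'$ in the interior of $K_\eta$,
\begin{equation}\label{eq:tangent}
H(q+q')\le H(q)+\kappa DH_0(q)\cdot q'-c_1\kappa\Phi(q')+C/\kappa.
\end{equation}
\end{lemma}

\begin{proof}
We have $|DH-\kappa DH_0|\les1$ on $B_{1/2}$. This is trivial for $\eta=0$. Otherwise $H=(k(\eta d)/\eta)^{3/4}$, and by Lemma \ref{lem:kappa} (ii), $k(s)/s=\kappa^{4/3}(1+O(1/\kappa))$ for $s\le4\eta$. Since $k$ is concave, the same holds for $k'(s)$ when $s\le2\eta$. It remains to note that $d=1-q_1-\frac12q_2^2+O(\eta)$ in $C^1(B_{1/2})$.

For $|q'|\le\frac14$ we deduce that $H(q+q')-H(q)-\kappa DH_0(q)\cdot q'\le-c\kappa|q'|^2+C|q'|$, and Young's inequality gives \eqref{eq:tangent}. For larger $q'$, concavity along the ray bounds the same expression by $-c\kappa|q'|$.
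\end{proof}

\subsection{The coarse-graining estimate}

The boundary of the square will be treated by reflection. We therefore assume only that $Q$ is cut by a bounded number of lines into convex pieces $P$, on each of which $\xi$ is a signed Poisson process of intensity $A$. Different pieces need not be independent.

A pair $(\varphi,\zeta)$ is \emph{admissible} if $\varphi\in C^{1,1}(\R^2)$ with $|\nabla\varphi|\le\frac14$ and $|\nabla^2\varphi|\le\tau$, the function $\zeta$ is Lipschitz and vanishes outside $Q$, and $\nabla(\varphi+\zeta)\in K_\eta$. In particular $\zeta\in\cC$. We put
\[
G(\varphi,\zeta):=\la\zeta,\xi\ra-\kappa\int\zeta\,\cL\varphi-\int_QH(\nabla\varphi),\qquad E_\rho(\zeta):=\int\Phi(\nabla\zeta_\rho).
\]

\begin{proposition}\label{prop:main}
\begin{itemize}
\item[(i)] With the supremum taken over all admissible pairs,
\[
\EE\sup\Big(G(\varphi,\zeta)+\frac{c_1}2\kappa E_{\rho_0}(\zeta)\Big)\le C\,\frac{\log\tau}\kappa.
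\]
\item[(ii)] With probability at least $1-\exp(-\tau^{10})$, every $\varphi$ as above belongs to an admissible pair $(\varphi,\psi)$ with $|\psi|\le2\rho_0^2$ and $G(\varphi,\psi)\ge-1/\kappa$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1.} [Reduction to one scale] Let $\gamma:=50^{-40}$. We shall prove that for $\exp(-\tau^{1/3})\le\rho\le\rho_0$,
\begin{equation}\label{eq:onescale}
\EE\sup\big(G+c_1\kappa E_\rho-\gamma c_1\kappa E_{\rho^{50}}\big)\le C\,\frac{\log(1/\rho)}\kappa.
\end{equation}
To deduce (i), take $\rho=\rho_0^{50^i}$ for all permitted $i=0,\dots,i_*$, multiply by $\gamma^i$ and sum. The energies telescope. The last one is negligible because $E_\rho\les1$ by \eqref{eq:BV}, while $50^{i_*+1}\ge\tau^{1/4}$ and thus $\gamma^{i_*+1}\le\tau^{-10}$. In the proof of \eqref{eq:onescale} we may neglect errors of size $C\kappa\rho^{1/4}\le1/\kappa$.

\emph{Step 2.} [Splitting the points] Fix a piece $P$ and extend $\xi|_P$ to a signed Poisson process in the plane. Cover $Q$ by cells of side $s:=\rho^{20}$. Outside an event of probability $\exp(-A^{0.1})$, the number of points of each color in each cell is within $A^{0.6}$ of $As^2$. We condition on this, which has a negligible effect on the expectations below.

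Choose at random $\lfloor As^2-A^{0.6}\rfloor$ points of each color in each cell, and let $\xi^0$ be the part of $\xi$ which they form. Given the numbers of points, $\xi-\xi^0$ is independent of $\xi^0$, and its mean is the function $\bar\xi$ of cell averages of $\xi$. Lemma \ref{lem:sparse} applies to each color of $\xi-\xi^0$ and gives
\begin{equation}\label{eq:split}
\EE\sup_{\zeta\in\cC}|\la\one_P\zeta,\xi-\xi^0-\bar\xi\ra|\les A^{-0.04}.
\end{equation}

\emph{Step 3.} [The cell averages] Let $J:=\nabla\Delta^{-1}(\one_P\bar\xi)$. By \eqref{eq:BV},
\[
\la\one_P\zeta,\bar\xi\ra=-\int_{2Q}J\cdot\nabla\zeta_{\rho^{50}}+O(\rho^{50}\sup|\bar\xi|),\qquad\EE\sup|\bar\xi|\les s^{-2}=\rho^{-40}.
\]
The vector $J(x)$ is the integral against $\xi$ of a kernel bounded by $C/(s+|x-\cdot|)$. Hence $\EE|J(x)|^2\les\log(1/\rho)\le\tau^{1/3}$. For every fixed $\gamma'>0$ we have
\[
|J||q|\le\gamma'\kappa\Phi(q)+\frac{C|J|^2}{\gamma'\kappa}+|J||q|\one_{|J|>c\gamma'\kappa}.
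\]
We use this with $q=\nabla\zeta_{\rho^{50}}$, so that $|q|\les\rho^{-50}$. By \eqref{eq:Wu}, the last term contributes at most $\rho^{-50}\exp(-c\sqrt\tau)$ in expectation. Therefore
\begin{equation}\label{eq:coarse}
\EE\sup\big(\la\one_P\zeta,\bar\xi\ra-\gamma'\kappa E_{\rho^{50}}(\zeta)\big)\le C(\gamma')\frac{\log(1/\rho)}\kappa.
\end{equation}
We take for $\gamma'$ the constant $\gamma c_1$ divided by the number of pieces.

\emph{Step 4.} [Concentration within a class] Partition the admissible pairs into at most $\exp(\rho^{-13})$ classes such that, within a class, $\nabla\varphi$ is determined up to $\rho$ on $2Q$, and $\zeta$ is determined up to $\rho^6$ on the grid $\rho^6\Z^2$. Fix a class and a member $(\varphi^0,\zeta^0)$, and let $\cY$ be the set of differences $\zeta-\zeta^0$ in this class.

Consider $Z:=\sup\la\one_P\zeta,\xi^0\ra$, the supremum being over the class. Moving one point of $\xi^0$ within its cell $I$ lowers $Z$ by at most $A^{-1/2}\osc_I(\one_P\zeta)$, where $\zeta$ is an almost maximizer. By \eqref{eq:BV}, the hypothesis of \eqref{eq:BLM} holds with $\sigma^2\les s$. Moreover, $\xi^0$ is centered and so is $\xi-\xi^0$ given $\xi^0$. By Jensen's inequality $\EE Z\le W(\one_P\cY)$, up to the negligible effect of the conditioning. Since $(s\rho^{-13})^{1/2}\le\rho$, we obtain
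\begin{equation}\label{eq:classes}
\EE\max_{\text{classes}}\big(Z-W(\one_P\cY)\big)\le C\rho.
\end{equation}

\emph{Step 5.} [Averaging over translations] We now bound $W(\one_P\cY)$. By \eqref{eq:onesided}, comparing with grid points just behind and just ahead, every element of $\cY$ is bounded in absolute value by
\[
\omega:=\zeta^0(\cdot-6\rho^6e_1)-\zeta^0(\cdot+6\rho^6e_1)+C\rho^6.
\]
This function need not be small, but $\omega_\rho\les\rho^5$ and $\int_{2Q}\omega\les\rho^6$.

Take a grid of squares $I$ of side $\rho^3$ and a partition of unity $\chi_I$, with $\chi_I$ supported in the concentric square $I^+$ of side $\rho^3+2\rho^4$ and $|\nabla\chi_I|\les\rho^{-4}$. Let $\mathcal N(P)$ be the set of squares within distance $2\rho$ of $P$. Then $\chi:=\sum_{\mathcal N(P)}\chi_I$ equals one on $P+B_\rho$. By translation invariance and \eqref{eq:jensen},
\[
W(\one_P\cY)\le\int\phi_\rho(h)\,W\big(\chi\,\cY(\cdot-h)\big)\,dh\le W(\chi\cY')\le\sum_{I\in\mathcal N(P)}W(\chi_I\cY').
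\]
Here $\cY'$ consists of the averages $g=\int\phi_\rho(h)g^h(\cdot-h)\,dh$, where $h\mapsto g^h\in\cY$ is measurable and takes finitely many values. Such a function satisfies $|g|\le\omega_\rho\les\rho^5$. By convexity, $\nabla g+\nabla(\varphi^0+\zeta^0)_\rho\in K_\eta+\overline B_\rho$ in $\frac32Q$.

Let $q_I\in K_\eta$ be the value of $\nabla(\varphi^0+\zeta^0)_\rho$ at the center of $I$. The second derivatives of $(\varphi^0+\zeta^0)_\rho$ are $\les\rho^{-2}$. Hence, with $\beta:=C\rho$ and $q_I':=q_I/(1+\beta)$,
\[
\nabla(\chi_Ig)\in K_\eta-q_I+B_\beta\subset(1+\beta)(K_\eta-q_I').
\]
By concavity $d(q_I')\ge\beta/(1+\beta)$, so that $|\chi_Ig|\le\rho_0^2d(q_I')^{3/4}$. Thus \eqref{eq:WH} applies in $I^+$, and
\begin{equation}\label{eq:Wclass}
W(\one_P\cY)\le(1+C\rho)\sum_{I\in\mathcal N(P)}|I|\,H(q_I').
\end{equation}

\emph{Step 6.} [Proof of \eqref{eq:onescale}] We sum \eqref{eq:Wclass} over the pieces. The squares counted more than once have total area $\les\rho$. Since $H(q)\le\kappa(1+|q|)^{3/4}$ and $\sum|I||q_I|\les1$, H\"older's inequality bounds their contribution by $C\kappa\rho^{1/4}$. The union of all the squares contains the support of $\zeta_\rho$ and exceeds $Q$ by area $\les\rho$. For each member $(\varphi,\zeta)$ of the class we have $|\nabla(\zeta-\zeta^0)_\rho|\les\rho^{-3}\int_{2Q}\omega\les\rho^3$, and therefore
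\[
|q_I'-\nabla\varphi-\nabla\zeta_\rho|\les\tau\rho+\rho|q_I|\qquad\text{in }I.
\]
Apply \eqref{eq:tangent} with $q=\nabla\varphi(x)$ and $q+q'=q_I'$, and note that its right side is $C\kappa$-Lipschitz in $q'$. We get
\[
\sum_PW(\one_P\cY)\le\int_QH(\nabla\varphi)+\kappa\int DH_0(\nabla\varphi)\cdot\nabla\zeta_\rho-c_1\kappa E_\rho(\zeta)+\frac C\kappa.
\]
The second integral equals $\int\zeta_\rho\,\cL\varphi=\int\zeta\,\cL\varphi+O(\tau\rho)$. Together with \eqref{eq:split}, \eqref{eq:coarse} and \eqref{eq:classes}, this proves \eqref{eq:onescale}.

\emph{Step 7.} [Proof of (ii)] Take a grid of squares $I$ of side $\rho_0$ and keep those which lie in a single piece. They cover $Q$ up to area $C\rho_0$. For $q\in\rho_0\Z^2\cap B_{1/2}$, consider the supremum of $\la\cdot,\xi\ra$ over $\cV(I,K_\eta-q,\rho_0^2d(q)^{3/4})$. By \eqref{eq:local}, its mean is at least $(1-C\sqrt{\rho_0})|I|H(q)$. By \eqref{eq:Wu}, it is within $\sqrt{\rho_0}|I|$ of its mean, except with probability $2\exp(-c/\rho_0)$. We take a union bound over $I$ and $q$.

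Given $\varphi$, choose for each $I$ such a $q$ within $C\tau\rho_0$ of $\nabla\varphi|_I$, and an almost maximizer $\psi_I$. Since $K_\eta\supset B_1$, the function $\psi:=(1-C\tau\rho_0)\sum_I\psi_I$ makes $(\varphi,\psi)$ admissible. It satisfies $|\psi|\le2\rho_0^2$ and $G(\varphi,\psi)\ge-C\kappa\sqrt{\rho_0}\ge-1/\kappa$.
\end{proof}

\begin{corollary}\label{cor:kappa}
We have $\kappa_0(m\log^{40}m)\le\kappa_0(m)+C\log\log m/\sqrt{\log m}$. Consequently $\kappa\sim\sqrt\tau$, and $W(\cC)\les\sqrt\tau$ at intensity $A$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:main} (i) with $\eta=0$ and $\varphi=0$ gives $W(\cV(Q,K_0,\infty))\le|Q|\kappa+C\log\tau/\sqrt\tau$. By \eqref{eq:local}, the left side is at least $(1-C\sqrt{\rho_0})|Q|\kappa_0(\tau^{40}m)$. As $\log m\le\tau\les\log m$, this is the first claim. It says that when $b=\log m$ grows by $40\log b$, the increment of $\kappa_0$ is at most $C$ times that of $\sqrt b$. Hence $\kappa_0(m)\les\sqrt{\log m}$. The bound on $W(\cC)$ follows by rescaling $100Q$ to $Q$.
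\end{proof}

\subsection{Bad boxes and the comparison principle}

Put $\lambda:=\log n$. Let $\xi$ be a signed Poisson process of intensity one on $[0,\sqrt n]^2$, extended to $\R^2$ by successive reflections in the sides. The small constant $c_0$ will be fixed in \eqref{eq:Gamma}.

A \emph{box} is a rectangle $z+TQ$, where $Tx:=r(x_1e+\sqrt\eta\,x_2e^\perp)$, with the following parameters. The number $\eta\le1$ is an integer power of $1+c_0$. The direction $e$ belongs to a fixed maximal $c_0\sqrt\eta$-separated subset of the unit circle. The length $r\le20\sqrt n$ is dyadic, and $z\in T\Z^2$. We associate to the box $A:=r^2\sqrt\eta$, and $\tau,\rho_0,\kappa$ as in \eqref{eq:parameters}.

In the \emph{coordinates of the box}, we pull $\xi$ back by $x\mapsto z+Tx$ and multiply it by $A^{-1/2}$. We replace a function $u$ by
\[
v(x):=\frac{u(z+Tx)-(1-\eta)rx_1}{\eta r}.
\]
By \eqref{eq:disc}, $u$ is $1$-Lipschitz if and only if $\nabla v\in K_\eta$.

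A box is \emph{thin} if $\eta\le\lambda^{-21}$ and $\tau\ge\sqrt\lambda$. Proposition \ref{prop:main} applies to thin boxes, and we call a thin box \emph{regular} if the conclusion of part (ii) holds in it. For a thin box and a dyadic number $t$ with
\begin{equation}\label{eq:ranget}
C_1\sqrt{\log\lambda/\tau}\le t\le4,
\end{equation}
let $Z_t$ be the supremum of $G(\varphi,\zeta)$ over those admissible pairs for which $|\zeta|\le t$ everywhere and $|\zeta|\ge t/10$ on a connected set of diameter at least $1/20$. By \eqref{eq:onesided}, such a pair has $|\zeta_{\rho_0}|\ge t/20$ on a translate of this set. Integrating along horizontal or vertical lines gives $\int|\nabla\zeta_{\rho_0}|\ges t$. By Jensen's inequality, $\frac{c_1}2E_{\rho_0}(\zeta)\ge3c_2t^2$ for some $c_2>0$. For $C_1$ large, Proposition \ref{prop:main} (i) yields
\begin{equation}\label{eq:meanZ}
\EE Z_t\le-2c_2\kappa t^2.
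\end{equation}
We call the box \emph{$t$-bad} if $Z_t\ge-c_2\kappa t^2$.

A box is \emph{near} a point $x_0$ and a direction $e_0$ if $x_0\in z+\lambda^{10}TQ$ and the lines $\R e$ and $\R e_0$ make an angle at most $\lambda^{10}\sqrt\eta$. Let $t_j$ be the largest $t$ such that some box near $(x_0,e_0)$ with $4^j\le A<4^{j+1}$ is $t$-bad, with $t_j:=0$ if there is none. We put
\[
\Theta(x_0,e_0):=\sum_jt_j.
\]

\begin{lemma}\label{lem:Theta}
If $C_1$ is large enough, then $\PP[\Theta(x_0,e_0)\ge\sqrt{s\log\lambda}]\le2e^{-cs}$ for all $s>0$.
\end{lemma}

\begin{proof}
Fix a family of thin boxes, indexed by distinct integers $j$ with $4^j\le A_j<4^{j+1}$, and numbers $t_j'$ as in \eqref{eq:ranget}. Let $\Sigma:=\sum\tau_jt_j'^2$ and $Z:=\sum\sqrt{\tau_j}Z_{t_j'}$. Adding a point at $x\in[0,\sqrt n]^2$ changes $Z$ by at most
\[
F(x):=\sum_j\sqrt{\tau_j}\,t_j'A_j^{-1/2}N_j(x)\le1,
\]
where $N_j(x)\les1$ counts the reflected images of $x$ in the box of index $j$. Since $\int N_iN_j\les\min(A_i,A_j)\les2^{-|i-j|}\sqrt{A_iA_j}$, we have $\int F^2\les\Sigma$. If every box of the family is $t_j'$-bad, then $Z-\EE Z\ges\Sigma$ by \eqref{eq:meanZ}. By \eqref{eq:Wu} this has probability at most $e^{-2c\Sigma}$, with $c$ independent of $C_1$.

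There are at most $\lambda^C$ choices of a thin box near $(x_0,e_0)$ together with a value $t$, and each has $\tau t^2\ge C_1^2\log\lambda$. For $C_1$ large, the sum of $e^{-c\Sigma}$ over all families is therefore at most $2$. Hence $\sum_jj\,t_j^2\les s$ with probability at least $1-2e^{-cs}$. We conclude by the Cauchy--Schwarz inequality, since only $j\les\lambda$ occur.
\end{proof}

We can now state the main result of this section.

\begin{proposition}\label{prop:comparison}
There is $c_3>0$ such that the following holds in the coordinates of a thin box with $\tau\ge2\sqrt\lambda$. Let $B\subset B_{50}$ be a disc of radius at most $\frac18$, let $|f|\le1$ and $2C_1\sqrt{\log\lambda/\tau}\le\eps\le1$. Assume that $\nabla v\in K_\eta$ and that
\begin{equation}\label{eq:almostmax}
\la g,\xi\ra+\kappa f\int g\le c_3\eps\kappa\int|g|+\tau^{-10}
\end{equation}
for all $g\in\cC-\cC$ which vanish outside $B$ and satisfy $\nabla(v+g)\in K_\eta$.

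If $v$ is not an $(\eps,f)$-solution in $B$, then there is a thin box which meets $B$, has the same $\eta$ and $e$, and has length $\theta r$ with $\tau^{-1}\le\theta\le1$, and which is either not regular or $t$-bad for some $t\ge\eps/\sqrt\theta$.
\end{proposition}

\begin{proof}
The two signs in \eqref{eq:defsol} are treated in the same way. So let $\cL\varphi+f\le0$ in $U$, with $\sup_{\partial U}(v-\varphi)=0$ and $M:=\max_U(v-\varphi)>\eps$.

\emph{Step 1.} [Choice of the box] Let $U_j$ be the component of $U\cap\{v-\varphi>(1-2^{-j})M\}$ which contains a fixed maximum point, and let $d_j$ be its diameter. Since $\partial_1(v-\varphi)\le\frac54$, we have $2^{-j}M\le\frac54d_j$. So there is a first $j\ge0$ with $d_{j+1}\ge d_j/4$, and it satisfies $d_j\le4^{-j}$. Thus
\[
\eps\sqrt{d_j}\le2^{-j}M\le\tfrac54d_j.
\]
Take $\theta$ dyadic in $[2d_j,4d_j)$, so that $\eps^2\le\theta\le1$, and a box of length $\theta r$ containing $U_j$. We may assume that it is regular, and we pass to its coordinates. This multiplies $\cL\varphi$, $f$ and $c_3\eps$ by $\theta$, and the term $\tau^{-10}$ in \eqref{eq:almostmax} by $\theta^{-2}\le\tau^2$. By Corollary \ref{cor:kappa}, its parameter $\kappa'$ satisfies $|\kappa-\kappa'|\le1$.

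After adding a constant to $\varphi$, the function $v-\varphi$ vanishes on $\partial U_j$ and has maximum $M':=2^{-j}M/\theta$ in $U_j$, where $\eps/(2\sqrt\theta)\le M'\le1$. It is at least $M'/2$ on $U_{j+1}$, whose diameter is now at least $1/16$. Let $t$ be dyadic in $[2M',4M')$.

\emph{Step 2.} [The box is $t$-bad] Let $\psi$ be given by Proposition \ref{prop:main} (ii), and put
\[
g:=\big(v-\varphi-\psi-\sup|\psi|\big)_+\one_{U_j},\qquad\zeta:=\psi+g.
\]
Almost everywhere, the gradients of $\varphi+\zeta$ and of $v-g$ are equal to $\nabla v$ or to $\nabla(\varphi+\psi)$. Hence $(\varphi,\zeta)$ is admissible, and $-g=\psi-\zeta$ is allowed in \eqref{eq:almostmax}. We have $|\zeta|\le t$, and $\zeta\ge t/10$ on $U_{j+1}$. Using $g\ge0$, $-\cL\varphi\ge\theta f$ in $U_j$, and \eqref{eq:almostmax}, we find
\[
G(\varphi,\zeta)=G(\varphi,\psi)+\la g,\xi\ra-\kappa'\int g\,\cL\varphi\ge-\frac1{\kappa'}-4t(c_3\eps\kappa+1)-\tau^{-8}.
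\]
Since $t\ge\eps$ and $\kappa\eps\gg1$, this is at least $-c_2\kappa't^2$ if $c_3$ is small.
\end{proof}

\section{Application to the longest edge}

We rescale \eqref{eq:problem} to $[0,\sqrt n]^2$ and write $\xi=\sum\delta_{X_i}-\sum\delta_{Y_i}$. This is a signed Poisson process conditioned on an event of probability $\ges1/n$. A \emph{Kantorovich potential} is a maximizer $u$ of $\la u,\xi\ra$ in the set $\Lip$ of $1$-Lipschitz functions. By duality,
\begin{equation}\label{eq:duality}
u(X_i)-u(Y_{\pi(i)})=|X_i-Y_{\pi(i)}|\qquad\text{for all }i.
\end{equation}

A pair $(x,y)$ is \emph{$\eta'$-tight} for a function $u$ if $u(x)-u(y)\ge(1-\eta')|x-y|$. When the segment is divided into equal parts, one of them is again $\eta'$-tight. A box \emph{fits} $(x,y,\eta')$ if it contains $y$, its parameter $\eta$ is the largest permitted value not exceeding $\eta'$, its direction is within $c_0\sqrt\eta$ of that of $x-y$, and $r\le|x-y|\le8r$.

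For such a box, let $h$ be a vector with $r/2\le|h|\le8r$ whose direction is within $2c_0\sqrt\eta$ of $e$. A direct computation shows that for $c_0$ small and some universal $\Lambda$,
\begin{equation}\label{eq:Gamma}
\Gamma(w):=\frac{(1-\eta')(|h+Tw|-|h|)-(1-\eta)rw_1}{\eta r}
\end{equation}
satisfies $|\nabla\Gamma(0)|\le\frac1{16}$ and $|\nabla^2\Gamma|\le\Lambda$ in $B_{1/4}$. We take $\rho_*$ from Lemma \ref{lem:twopoint} for this $\Lambda$.

\subsection{The upper bound}\label{sec:upper}

\begin{proof}[Proof of the upper bound in Theorem \ref{theo:main}]
\emph{Step 1.} [The setup] We extend $\xi$, the matching and a Kantorovich potential $u$ to $\R^2$ by reflection. By \eqref{eq:duality}, $\la g,\xi\ra\le0$ whenever $g$ has compact support and $u+g$ is $1$-Lipschitz. So \eqref{eq:almostmax} holds with $f=0$ in every box.

By Proposition \ref{prop:main} (ii) and Lemma \ref{lem:Theta} with $s=C\lambda$, the following holds with probability at least $1-n^{-11}$. For every $(x_0,e_0)$ in an $n^{-2}$-net of points of the square and of directions, all thin boxes near $(x_0,e_0)$ are regular and
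\begin{equation}\label{eq:Thetabound}
\Theta(x_0,e_0)\les\sqrt{\lambda\log\lambda}.
\end{equation}
Consider an edge of length $r_0\ge e^{2\sqrt\lambda}$, and let $(x_0,e_0)$ be the element of the net closest to its blue endpoint and its direction. The edge is $\eta_0$-tight for $\eta_0:=1/r_0$. As long as $\eta_k\le\lambda^{-21}$, we shall pass from an $\eta_k$-tight pair of length $r_k$ to an $\eta_{k+1}$-tight pair of length $r_{k+1}$. Both sequences will be nondecreasing, and $A_k:=r_k^2\sqrt{\eta_k}$ will grow at least by a factor $4$ at each stage. Since $\osc u\le\sqrt{2n}$, we have $r_k\le2\sqrt n$ at every stage, and there are at most $C\lambda$ stages.

\emph{Step 2.} [One move] Fix $k$, a small universal dyadic $\delta_*$, and a dyadic $\delta$ with
\[
C\sqrt{\log\lambda/\log A_k}=:\underline\delta_k\le\delta\le\delta_*.
\]
Define
\[
\sigma(s):=\eta_k\big((1+2\delta)s-\delta\sqrt{r_ks}\big),\qquad\Psi(x,y):=u(x)-u(y)-|x-y|+\sigma(|x-y|).
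\]
The given pair has $\Psi\ge\delta\eta_kr_k$. Let $(x,y)$ be any pair with this property and with $s:=|x-y|<2r_k$. Since $\Psi\le\sigma(s)\le2\eta_ks$, we have $s\ge\delta r_k/2$. Hence $\delta':=\delta\sqrt{r_k/s}\le\sqrt{2\delta_*}$.

Take a box which fits $(x,y,\eta_k)$, and $\eps:=c\delta'$. We claim that either Proposition \ref{prop:comparison} produces an irregular or bad box, or
\begin{equation}\label{eq:move}
\Psi(x+Tw,y+Tw')>\Psi(x,y)+\eps\eta r\qquad\text{for some }w,w'\in B_{\rho_*}.
\end{equation}
Suppose that neither happens. Let $v_+$ and $v_-$ be the function $v$ recentered at $x$ and at $y$ respectively, with $v_\pm(0)=0$. They are $(\eps,0)$-solutions in $B_{\rho_*}$, and
\begin{equation}\label{eq:nomove}
v_+(w)-v_-(w')\le\widetilde\Gamma(w-w')+\eps.
\end{equation}
Here $\widetilde\Gamma$ vanishes at $0$ and differs from the function $\Gamma$ for $h=x-y$ by $O(\delta')$ in $C^2(B_{1/4})$. So \eqref{eq:twopoint} holds, and Lemma \ref{lem:twopoint} (ii) gives $v_+-v_-\ge-C\eps$ in $B_{\rho_*/16}$. Now take $w$ with $|w|=\rho_*/20$ and $Tw$ parallel to $x-y$, and add \eqref{eq:nomove} for $(w,0)$ and for $(0,w)$. Since $\sigma''\sim\eta_k\delta'/s$ near $s$,
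\[
v_+(w)-v_-(w)\le\widetilde\Gamma(w)+\widetilde\Gamma(-w)+2\eps\le-c\delta'+2\eps.
\]
This is a contradiction if $\eps/\delta'$ is small enough, and the claim follows.

\emph{Step 3.} [One stage] Starting from the given pair, we repeat the move \eqref{eq:move}. Each move increases $\Psi$ by at least $c\delta^{3/2}\eta_kr_k$, while $\Psi\le4\eta_kr_k$ as long as $s<2r_k$. So after fewer than $\lambda$ moves one of two things happens. Either $s\ge2r_k$, and then the pair is $(1+2\delta)\eta_k$-tight because $\Psi\ge0$. In this case we say that $\delta$ succeeds. Or we find an irregular or $t$-bad box. In the latter case its parameter $A'\sim A_k(\theta s/r_k)^2$ satisfies
\begin{equation}\label{eq:failure}
A'\les A_k\qquad\text{and}\qquad\delta\les t\,(A'/A_k)^{1/4}.
\end{equation}
If some $\delta$ succeeds, we take the smallest one, keep the resulting pair, and put $\eta_{k+1}:=(1+2\delta)\eta_k$. If none succeeds, we keep the old pair and put $\eta_{k+1}:=16\eta_k$.

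The boxes found in this way are near $(x_0,e_0)$, and in particular regular. Indeed, a pair considered at stage $k$ is reached by at most $C\lambda^2$ moves. Each turns the pair by at most $C\sqrt{\eta_k}$ and displaces it by $O(1)$ in the coordinates of its box. So the direction stays within $C\lambda^2\sqrt{\eta_k}$ of $e_0$, and the pair stays within $C\lambda^2r_k$ of $x_0$ along $e_0$ and within $C\lambda^4r_k\sqrt{\eta_k}$ across. The box found has length at least $\lambda^{-2}r_k$, which gives the claim.

Applying \eqref{eq:failure} to half the smallest successful $\delta$ (if this is in the permitted range), or to $\delta_*$ if none succeeds, we obtain in all cases
\[
\log\frac{\eta_{k+1}}{\eta_k}\les\underline\delta_k+\sum_{j:\,4^j\le CA_k}t_j\,(4^j/A_k)^{1/4}.
\]

\emph{Step 4.} [Conclusion] We sum over $k$ until $\eta_k$ exceeds $\lambda^{-21}$. Since $A_k$ grows geometrically,
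\[
\log r_0-21\log\lambda\les\sum_{1\le k\le C\lambda}\sqrt{\frac{\log\lambda}k}+\Theta(x_0,e_0)\stackrel{\eqref{eq:Thetabound}}{\les}\sqrt{\lambda\log\lambda}.\qedhere
\]
\end{proof}

\subsection{The lower bound}\label{sec:lower}

Divide $[0,\sqrt n]^2$ into $\lceil n^{0.45}\rceil^2$ congruent square cells. Let $D_i$ be the disc of radius $\exp(2\lambda^{0.7})$ at the center of the $i$-th cell. With probability at least $1-\exp(-n^{0.01})$, the number of points of each color in each cell is within a factor $1\pm n^{-0.04}$ of its mean. We condition on such numbers, so that the points are independent and uniform in their cells.

Let $\eta_*:=\exp(-c_*\sqrt{\lambda\log\lambda})$. Let $\Lip^*$ be the set of $u\in\Lip$ such that
\[
u(x)-u(y)\le(1-\eta_*)|x-y|\qquad\text{whenever $x,y$ lie in one $D_i$ and }|x-y|\ge\exp(\lambda^{0.6}).
\]
Fix a measurable choice $u^*(\xi)$ of a maximizer of $\la\cdot,\xi\ra$ in $\Lip^*$. The gain from dropping the constraint in $D_i$ is
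\[
\Delta_i(\xi):=\sup\{\la u-u^*(\xi),\xi\ra:\ u\in\Lip,\ u=u^*(\xi)\text{ outside }D_i\}\ge0.
\]

\begin{proposition}\label{prop:gain}
If $c_*$ is small enough, then $\PP[\Delta_i\ge1]\ge n^{-0.1}$ for every $i$.
\end{proposition}

\begin{proof}
We use small constants which are chosen in the following order: $\bar\eps$ and $c_4$, then a dyadic $\vartheta$, then $c_5$, and finally $c_*$. Let $r_0\sim\exp(\lambda^{0.7})$ be dyadic, let $r_k:=\vartheta^kr_0$, and let $k_*$ be the last index with $r_k\ge\exp(\lambda^{0.6})$. We call $k$ \emph{early} if $k\le\lambda^{0.1}$ and \emph{late} if $2\lambda^{0.1}\le k<k_*$. We set
\begin{align*}
&s_k:=\lambda^{0.4},&&\eps_k:=\bar\eps,&&a_k:=\bar\eps&&\text{for early }k,\\
&s_k:=c_5\Big(\frac\lambda{\log\lambda\,\log r_k}\Big)^{1/2},&&\eps_k:=\frac{c_4s_k}{\sqrt{\log r_k}},&&a_k:=\frac{\rho_*}{16}&&\text{for late }k.
\end{align*}
The sum of $1/\log r_k$ over late $k$ is comparable to $\log\lambda/\log(1/\vartheta)$. Therefore
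\begin{equation}\label{eq:sums}
\sum_ks_k^2\les\lambda^{0.9}+c_5^2\lambda,\qquad\sum_{k\text{ late}}\eps_k\ges\frac{c_4c_5}{\log(1/\vartheta)}\sqrt{\lambda\log\lambda}.
\end{equation}

\emph{Step 1.} [Displacing points] Consider a box of length $r_k$, with $k$ early or late. In its coordinates, take $\tilde x,\tilde y\in\lambda^{-1}\Z^2\cap B_{15}$ such that $h:=(\tilde x-\tilde y)/4$ has $|h|\ge\frac12$. For $l=1,2,3$ let $S_l$ be the disc of radius $a_k$ around $z_l:=\tilde y+lh$. The corresponding \emph{push} translates by $h$, independently, each red point of $S_1$ with probability $3s_kA^{-1/2}$ and each red point of $S_2$ with probability $s_kA^{-1/2}$.

A \emph{history} $\hs$ consists of boxes of lengths $r_0,\dots,r_k$ with $k\le k_*$, some of which carry a push. We require that the first box contains the center of $D_i$ and has $\eta=1$. Each further box meets the $30$-fold enlargement of the previous one, and their axes make an angle at most $C\sqrt\eta$. Its parameter $\eta$ is at least $\eta_*/2$ and lies between half the previous value and the previous value. There are at most $\lambda^6$ choices at each index, and hence at most $\exp(\lambda^{0.8})$ histories.

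Let $\xi_\hs$ be obtained from $\xi$ by performing the pushes of $\hs$ in order, with the same randomness for common initial parts of histories. In $\xi_\hs$, the red points of the $i$-th cell are independent, with a density $1+f_\hs$ relative to the uniform law. The push of index $j$ contributes to $f_\hs$ the function
\begin{equation}\label{eq:density}
(1+o(1))\,A_j^{-1/2}F_j,\qquad F_j:=s_j(-3\cdot\one_{S_1}+2\cdot\one_{S_2}+\one_{S_3}).
\end{equation}
Its support has area $\les A_j$, and $A_{j+1}\le\vartheta^2A_j$. As in Lemma \ref{lem:Theta} we get $\int f_\hs^2\les\sum s_j^2$. By \eqref{eq:sums}, $\int f_\hs^2\le\lambda/50$ if $c_5$ is small. The density of the law of $\xi_\hs$ with respect to that of $\xi$ thus has second moment at most $\exp(2\int f_\hs^2)\le n^{0.04}$. By the Cauchy--Schwarz inequality,
\[
\PP[\Delta_i(\xi)\ge1]\ge n^{-0.04}\,\PP[\Delta_i(\xi_\hs)\ge1]^2.
\]
As there are only $n^{o(1)}$ histories, it suffices to show that with probability at least $\frac12$ some history has $\Delta_i(\xi_\hs)\ge1$.

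\emph{Step 2.} [A good event] With probability at least $\frac12$ the following statements hold.
\begin{itemize}
\item[(a)] All thin boxes in $D_i$ are regular for $\xi$. For the center and direction of any box of any history, $\Theta\le\lambda^{0.4}$, where only boxes in $D_i$ are counted. In the coordinates of any box of any history, $\sup_\cC|\la\cdot,\xi\ra|\le\lambda^{0.38}$.
\item[(b)] Every push of every history displaces some points, and at least a fixed fraction of them start in the concentric half $\frac12S_2$ of $S_2$.
\item[(c)] If $\hs$ ends at an early or late index $k$, then in the coordinates of its last box, for all $g\in\cC-\cC$,
\begin{equation}\label{eq:forcing}
\Big|\la g,\xi_\hs\ra-\la g,\xi\ra-\int gF\Big|\les\vartheta s_k\int|g|+A^{-0.04}.
\end{equation}
Here $F=F_k$ if the last box carries a push, and $F=0$ otherwise.
\end{itemize}
For (a), note that $\xi|_{D_i}$ is within $o(1)$ in total variation of a signed Poisson process, and that $D_i$ contains at most $\exp(C\lambda^{0.7})$ boxes with $\tau\ge\sqrt\lambda$. So (a) follows by a union bound from Proposition \ref{prop:main} (ii), Lemma \ref{lem:Theta}, and Corollary \ref{cor:kappa} with \eqref{eq:Wu}. Statement (b) follows from Bernstein's inequality. For (c), apply Lemma \ref{lem:sparse} to the initial and to the final positions of the displaced points, and use \eqref{eq:density}. The earlier pushes contribute a density $\les\sum_{j<k}s_j\vartheta^{k-j}\les\vartheta s_k$. Since $A\ge\exp(\lambda^{0.6})$, the union bound over histories is harmless in (b) and (c).

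We work on this event and assume, for a contradiction, that $\Delta_i(\xi_\hs)<1$ for all $\hs$.

\emph{Step 3.} [The iteration] We construct a history together with pairs of length in $[4r_k,8r_k]$. The $k$-th pair is $\eta_k$-tight for $u:=u^*(\xi_\hs)$, where $\hs$ includes the pushes of index less than $k$. Initially $\eta_0:=1$, and we take any pair of suitable length, ordered so that $u(x)\ge u(y)$, with $y$ at the center of $D_i$ if possible. If $x$ has to be the center, we allow the first box to be a fitting one, which changes the number of histories only by a constant factor. By definition of $\Lip^*$ we always have
\begin{equation}\label{eq:etastar}
\eta_k\ge\eta_*.
\end{equation}

At index $k$, append a box of length $r=r_k$ which fits the current pair and $\eta_k$, and put
\[
\Xi_u(x,y):=\frac{u(x)-u(y)-(1-\eta_k)|x-y|}{\eta r}.
\]
We name points by their coordinates in the box, but $|x-y|$ remains the original distance. Let $k$ be early or late, and $\eps:=\eps_k$. Move both ends of the pair inwards by $3/\lambda$ and round them to $\tilde x,\tilde y\in\lambda^{-1}\Z^2$. By \eqref{eq:onesided}, $\Xi_u(\tilde x,\tilde y)\ge-C/\lambda\ge-\eps$. Let $\xi'$ be obtained from $\xi_\hs$ by the corresponding push, and let $u':=u^*(\xi')$.

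We say that $u$ \emph{progresses} if $\Xi_u(x,y)>\eps$ for some $x,y\in B_{20}$ with $|x-y|\ge r/8$, and likewise for $u'$. Such a pair is $(1-\eps/50)\eta_k$-tight. If $u$ progresses we omit the push, and if only $u'$ progresses we keep it. In both cases we put $\eta_{k+1}:=(1-\eps_k/50)\eta_k$ and get the next pair by subdivision. If neither progresses we say that $k$ \emph{stalls}. In that case, and for the indices which are neither early nor late, we omit the push, subdivide the old pair, and put $\eta_{k+1}:=\eta_k$.

We shall prove that no early index stalls, and that a late index stalls only if Proposition \ref{prop:comparison}, applied in the $k$-th box with a tolerance comparable to $\eps_k$, produces a bad box for $\xi$. Let us see why this is enough. Such a box lies in $D_i$ and satisfies $\eps_k\les t(A'/A_k)^{1/4}$ with $A'\le A_k$. It is near the center and direction of the last box of our history, because the fewer than $\lambda$ later boxes have geometrically decreasing lengths and each turns by at most $C\sqrt{\eta_k}$. Summing as in Section \ref{sec:upper} and using (a), we get $\sum_{k\text{ stalls}}\eps_k\les\lambda^{0.4}$. By \eqref{eq:sums}, this contradicts \eqref{eq:etastar} for $c_*$ small.

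\emph{Step 4.} [A tight pair after the push] Suppose that $k$ stalls and, if $k$ is late, that no bad box is produced. Along a line $\Xi_u$ is additive, and $u$ does not progress. Hence $\Xi_u\ge-3\eps$ for every subsegment of $[\tilde y,\tilde x]$ at distance at least $r/8$ from both ends. We claim that
\begin{equation}\label{eq:flat}
\Xi_u(z+h,z)\ge-C\eps\qquad\text{for all }z\in S_1\cup S_2.
\end{equation}
For early $k$ the discs have radius $\eps$, and this follows from \eqref{eq:onesided} by comparison with the segment from $z_l-3\eps h$ to $z_{l+1}+3\eps h$.

For late $k$ the box is thin, once we know that no early index stalls. A gain of $1$ in the original units equals $(\eta r\sqrt A)^{-1}\le\tau^{-11}$ in those of the box. So $\Delta_i(\xi_\hs)<1$ and \eqref{eq:forcing} give \eqref{eq:almostmax} for $u$ with $f=0$, provided $\vartheta\ll c_3c_4$. Here we used $\kappa\sim\sqrt{\log r_k}$ from Corollary \ref{cor:kappa}. Let $v_+$ and $v_-$ be $v$ recentered at $z_{l+1}$ and $z_l$, with $v_\pm(0)=0$. They are $(4\eps,0)$-solutions in $B_{\rho_*}$, and
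\begin{equation}\label{eq:twopointXi}
v_+(w)-v_-(w')-\Gamma(w-w')=\Xi_u(z_{l+1}+w,z_l+w')-\Xi_u(z_{l+1},z_l)\le4\eps.
\end{equation}
Now \eqref{eq:flat} follows from Lemma \ref{lem:twopoint} (ii).

Since $u$ and $u'$ are maximizers in the same set, $\la u'-u,\xi'-\xi_\hs\ra\ge0$. This means that $\sum\Xi_{u'}(z+h,z)\ge\sum\Xi_u(z+h,z)$, where $z$ runs over the starting positions of the points displaced by the push. Every term on the left is at most $\eps$. By \eqref{eq:flat} and (b), there is a point
\begin{equation}\label{eq:goodz}
z\in\tfrac12S_2\qquad\text{with}\qquad\Xi_{u'}(z+h,z)\ge-C\eps.
\end{equation}

\emph{Step 5.} [Early indices do not stall] Let $v'$ be $u'$ in the coordinates of the box. Fix a small universal $a$, and then $\bar\eps\ll a^2$. Define
\[
g(z+w):=\big(\Xi_{u'}(z+h,z+w)+\tfrac12a^2-|w|^2\big)_+\one_{|w|<a}.
\]
This vanishes for $|w|$ close to $a$, since $u'$ does not progress. By \eqref{eq:Gamma}, on $\{g>0\}$ the function $v'+g$ is smooth with gradient in $B_{1/4}$. Thus $\nabla(v'+g)\in K_\eta$ and $-g\in\cC$. By \eqref{eq:goodz} and \eqref{eq:onesided}, $g(z+w)\ge a^2/4$ for $|w_2|\le w_1\le\bar\eps/4$, and these points lie in $S_2$. Moreover $g$ vanishes on $S_1$. By \eqref{eq:forcing} and (a),
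\[
\la g,\xi'\ra\ge(ca^2\bar\eps^2-C\vartheta)\lambda^{0.4}-2\lambda^{0.38}\ge1
\]
for $\vartheta$ small. This contradicts $\Delta_i(\xi')<1$.

\emph{Step 6.} [Late indices] The discs of radius $\rho_*/32$ around $z+h$ and $z$ lie in $S_3$ and $S_2$ respectively. By $\Delta_i(\xi')<1$ and \eqref{eq:forcing}, the function $v'$ satisfies \eqref{eq:almostmax} in them with $f_+:=s_k/\kappa$ and $f_-:=2s_k/\kappa$. As no bad box is produced, it is a $(C\eps,f_\pm)$-solution there. By \eqref{eq:goodz}, hypothesis \eqref{eq:twopoint} holds with error $C\eps$, as in \eqref{eq:twopointXi}. Lemma \ref{lem:twopoint} (i) now gives
\[
\frac{s_k}{\sqrt{\log r_k}}\les\frac{s_k}\kappa=f_--f_+\les\eps_k=\frac{c_4s_k}{\sqrt{\log r_k}}.
\]
The implicit constants are universal, so this is false for $c_4$ small.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{theo:main}]
\emph{Step 1.} [Existence of a very tight pair] Let
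\[
\Delta:=\max_{u\in\Lip}\la u,\xi\ra-\max_{u\in\Lip^*}\la u,\xi\ra.
\]
Modifications in different discs can be combined, so $\Delta\ge\sum_i\Delta_i$. By Proposition \ref{prop:gain}, $\EE\Delta\ge n^{0.8}$. Moving one point within its cell changes $\Delta$ by at most $Cn^{0.05}$. Applying \eqref{eq:BLM} to $-\Delta$ with $\sigma^2\les n^{1.1}$, we find that $\Delta>0$ with probability at least $1-\exp(-c\sqrt n)$. In this case a Kantorovich potential $u$ is not in $\Lip^*$. After subdivision, it has an $\eta_*$-tight pair in some $D_i$, of length between $R:=\eta_*^{-1/2}$ and $2R$. We now remove the conditioning on the numbers of points in the cells.

\emph{Step 2.} [From a tight pair to a long edge] Choose orthonormal coordinates in which this pair is $y=0$, $x=(|x|,0)$, and assume $u(0)=0$. Let $\ell:=R^{1/10}$. Since $u(x)\ge|x|-2/R$ and $u(x)-|x-z|\le u(z)\le|z|$, we have
\[
|u(z)-z_1|\les\ell^2/R\qquad\text{for }z\in[\tfrac R4,\tfrac{3R}4]\times[-2\ell,2\ell].
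\]
Suppose that all edges have length at most $\ell$. Let $X$ be a red point in the strip $[\frac R3,\frac{2R}3]\times[-1,1]$ and $Y$ its partner. By \eqref{eq:duality}, $|X-Y|-(X-Y)_1\les\ell^2/R$, and hence $(X-Y)_2^2\les\ell^3/R$. So every red point $X$ of the strip has a blue point in
\begin{equation}\label{eq:rectangle}
X+[-\ell,\ell]\times[-R^{-1/3},R^{-1/3}].
\end{equation}

With high probability no strip has this property. To see this, consider the Poisson process and a segment from an $n^{-2}$-net of the segments in the discs. Place $cR^{0.9}$ disjoint rectangles of size $4\ell\times4R^{-1/3}$ along the axis of its strip. Independently for each, with probability $\ges R^{-1/3}$, the rectangle contains no blue point while the concentric rectangle of size $1\times R^{-1/3}$ contains a red point. One such rectangle rules out \eqref{eq:rectangle} for all segments close to the given one. The probability that there is none is at most $\exp(-R^{1/2})\le\exp(-\lambda^2)$. This absorbs the union bound over the net and the conditioning on the total numbers of points.

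Therefore, with probability at least $1-n^{-11}$, some edge is longer than
\[
\ell=\eta_*^{-1/20}=\exp\Big(\frac{c_*}{20}\sqrt{\log n\,\log\log n}\Big).\qedhere
\]
\end{proof}

\end{document}
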